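\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemm}{Lemma}
\theoremstyle{remark}
\newtheorem{rema}{Remark}
\theoremstyle{definition}
\newtheorem{exam}{Example}
\newtheorem*{hypo}{Hypothesis (B$^*$)}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\bn{{\mathbf n}}
\def\cA{{\mathcal A}}
\def\cL{{\mathcal L}}
\def\cX{{\mathcal X}}
\def\Br{{\rm Br}}
\def\Pic{{\rm Pic}}
\def\Gal{{\rm Gal}}
\def\ord{{\rm ord}}
\def\Sha{{\rm III}}
\def\eps{\varepsilon}
\newcommand{\leg}[2]{\bigl(\frac{#1}{#2}\bigr)}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\title[Diagonal del Pezzo surfaces of degree two]
{On the Hasse principle for diagonal del Pezzo surfaces of degree~2}
\author{Claude}
\date{Autonomous unpublished manuscript}

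\begin{abstract}
Assuming Bunyakovsky's conjecture, we show that the Brauer-Manin obstruction
is the only obstruction to the Hasse principle for diagonal del Pezzo surfaces
of degree 2 over $\Q$ with generic Galois group. Without that conjecture, we
show that 100\% of the locally soluble diagonal surfaces have a rational
point, even when two coefficients are fixed. The proofs use the recent
$2$-converse theorem for elliptic curves.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A del Pezzo surface is a smooth projective surface with ample anticanonical
class, and its degree is the self-intersection of that class. Over a number
field the Hasse principle can fail in degrees 2, 3, and 4.
Colliot-Th\'el\`ene and Sansuc \cite{angers} asked whether the Brauer-Manin
obstruction accounts for every such failure.

Kresch and Tschinkel \cite{KT} studied the surfaces $S$ of degree 2 given by
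\begin{equation}
\label{eqn:d2}
w^2=Ax^4+By^4+Cz^4,
\end{equation}
with $A$, $B$, $C$ nonzero integers. They determined the Brauer groups and
found surfaces on which there is an obstruction. We address the converse
problem: to produce a rational point when there is no obstruction. Consider
the conditions:
\begin{itemize}
\item[(a)] none of $\pm AB$, $\pm AC$, $\pm BC$ is a square;
\item[(b)] some odd prime divides one coefficient to an odd power and does
not divide the other two;
\item[(c)] $ABC$ is not a square, and at most one of $-A$, $-B$, $-C$ is a
square.
\end{itemize}
Conditions (a) and (c) hold in the \emph{generic} case of \cite{KT}, where
$-1,2,A,B,C$ are independent modulo squares. In that case $\Pic(S)=\Z$ and
$\Br(S)/\Br(\Q)=\Z/2$.

Bunyakovsky's conjecture is Schinzel's hypothesis for a single polynomial: an
irreducible $f\in\Z[j]$ with positive leading coefficient and no fixed prime
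divisor takes infinitely many prime values. We need it in degrees 4 and 8.

\begin{theo}
\label{th:main}
Assume Bunyakovsky's conjecture, and let $S$ satisfy {\rm (c)}. If {\rm (a)}
holds, then the Brauer-Manin obstruction is the only obstruction to the Hasse
principle for $S$. If {\rm (b)} holds, then $S$ satisfies the Hasse principle.
\end{theo}

For almost all surfaces, no conjecture on primes is required.

\begin{theo}
\label{th:almost}
As $T\to\infty$, the surface \eqref{eqn:d2} violates the Hasse principle for
\begin{itemize}
\item[(i)] only $o(T^3)$ triples with $|A|,|B|,|C|\le T$;
\item[(ii)] only $o(T)$ integers $|A|\le T$, for any fixed $B$ and $C$.
\end{itemize}
\end{theo}

In both families a positive proportion of the surfaces are everywhere locally
soluble. For (i), take pairwise coprime coefficients with
$0<A\equiv1\pmod 8$; for (ii), take $0<A\equiv 1\pmod{8BC}$. So 100\% of the
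locally soluble surfaces have a rational point.

Most surfaces with an obstruction have $ABC$ equal to a square \cite{Shaw}.
To reach these we assume more. Let $f$ be as in Bunyakovsky's conjecture,
with root $\alpha$. A large prime value $q=f(j)$, with $j>0$, determines a
prime of $\Q(\alpha)$ of norm $q$, modulo which $\alpha\equiv j$. Its
Frobenius in an abelian extension is constrained by Artin reciprocity. The
following hypothesis says that there is no other constraint. We do not know
whether it follows from Schinzel's hypothesis.

\begin{hypo}
Bunyakovsky's conjecture holds. Moreover, for $f$ as above and
$M/\Q(\alpha)$ finite Galois, if a conjugacy class of $\Gal(M/\Q(\alpha))$ is
the Frobenius class of infinitely many of these primes, then so is every
class with the same image in the abelianisation.
\end{hypo}

\begin{theo}
\label{th:count}
Assume {\rm (B$^*$)}. Then Theorem \ref{th:main} holds without condition
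{\rm (c)}. The number of triples with $|A|,|B|,|C|\le T$ for which $S$
violates the Hasse principle is asymptotic to $c\,(T\log T)^{3/2}$, where
$c>0$ is the constant in Shaw's count \cite{Shaw} of Brauer-Manin
obstructions.
\end{theo}

The simplest instance of our method (Example \ref{exam:2}) says that when
$C=2$, the surface has a rational point as soon as $-(Ax^4+By^4)$ takes one
prime value congruent to $7$ mod $8$. In general, we look for a value $n$ of
$Ax^4+By^4$ for which descent forces the curve $w^2=Cz^4+n$ to have a point.
The last step is supplied by the \emph{$2$-converse theorem} of the preprint
\cite[Theorem 1.1]{OA}: if an elliptic curve over $\Q$ has a rational point
of order $2$ and its $2^\infty$-Selmer group has corank $r\le1$, then its
Mordell-Weil rank is $r$. All three theorems depend on this result. It is
used once, in Proposition \ref{prop:criterion}, where finiteness of $\Sha$
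for the curves $Y^2=X^3+DX$ would serve equally well.

The main difficulty is that the class $-AB$ can persist in both isogeny
Selmer groups throughout the pencil, even in the generic case. We therefore
enlarge the Selmer groups, by classes which pair nontrivially with $-AB$
under the Cassels-Tate pairing. The new classes must also be orthogonal to
our curve, and this is a nonabelian condition on the prime value. A
quadratic base change of the pencil turns it into a congruence condition.

We indicate the earlier work which is closest to ours.
\begin{itemize}
\item[(i)] \emph{Surfaces of degree $2$.} Schinzel's hypothesis settles the
question for conic bundles \cite{CTSD}, which include the locally soluble
surfaces \eqref{eqn:d2} with $-ABC$ a square. The obstruction on diagonal
surfaces is computed in \cite{KT}, \cite{Corn}, and counted in \cite{Shaw}.
We know of no previous proof of its sufficiency in the generic case, even a
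conditional one.
\item[(ii)] \emph{Pencils of curves of genus $1$.} The strategy of finding a
locally soluble fibre with small Selmer group is Swinnerton-Dyer's \cite{SD};
see \cite{CSS}, \cite{BSD}, \cite{CT}, \cite{Wit}. These works impose
hypotheses, such as Condition (D), to deal with persistent Selmer classes.
Harpaz \cite{Har} built the variation of the Cassels-Tate pairing into the
method, for Kummer varieties. Colliot-Th\'el\`ene and Skorobogatov
\cite{CTSk} have combined the method with \cite{OA}, for Kummer surfaces and
for certain pencils whose singular fibres are all rational.
\item[(iii)] \emph{Random surfaces.} The use of Schinzel's hypothesis on
average to produce rational points is due to Skorobogatov and Sofos
\cite{SS}. For recent results on conic bundles and cubic surfaces, see
\cite{FS} and \cite{BZ}.
\end{itemize}
The surfaces that we leave untreated are described in Remark \ref{rema:end}.

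\section{Geometry}
\label{sect:geom}
We write $\gen{d,e,\ldots}$ for the group generated by $d,e,\ldots$ modulo
squares. Put
$$F(x,y)=Ax^4+By^4,\qquad \beta=-AB.$$
For $n\ne0$ let $X_n$ be the curve of genus $1$ given by
$$w^2=Cu^4+nt^4$$
in $\PP(2,1,1)$. If $n=F(x,y)$, then $(w,u,t)\mapsto(w,xt,yt,u)$ embeds $X_n$
in $S$. As $(x:y)$ varies, these curves form a pencil. Let $\theta^4=-B/A$,
so that $A\theta^2=\sqrt\beta$, and set
$$K=\Q(\theta),\qquad L=K(\sqrt C).$$

\begin{lemm}
\label{lem:fields}
Suppose that neither of $\pm AB$ is a square. Then $F$ is irreducible. The
classes in $\Q^*/\Q^{*2}$ which become squares in $K$ and in $L$ form the
groups $\gen\beta$ and $\gen{\beta,C}$, respectively. An element of
$\Q(\sqrt\beta)$ which lies in $\Q^*L^{*2}$ has norm in $\gen{AB}$.
\end{lemm}

\begin{proof}
Put $k=\Q(\sqrt\beta)$. The norm of $\theta^2\in k$ is $B/A$, so
$\theta^2\notin\Q^*k^{*2}$. By Kummer theory, the classes in $k^*/k^{*2}$
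which become squares in $K$ and in $L$ form $\gen{\theta^2}$ and
$\gen{\theta^2,C}$. All the assertions follow.
\end{proof}

Next we construct the base change. It is suggested by the unirationality of
the Ch\^atelet surface $w^2-Cz^2=F(x,1)$; compare \cite{CTSSD}. A bar denotes
conjugation of a quadratic field, applied to the coefficients of a form.

\begin{prop}
\label{prop:base}
Suppose further that $L\ne K$. Let $x_0\in\Q$ and $n_0=F(x_0,1)$. There exist
a generator $\omega$ of $L$ over $\Q$ and quadratic forms $x,y\in\Q[a,b]$,
taking the values $x_0,1$ at $(1,0)$, such that
$$F(x,y)=n_0N_{L/\Q}(a-\omega b),\qquad x(\omega,1)=\theta\, y(\omega,1).$$
Moreover, the form $g=N_{L/\Q(\sqrt C)}(a-\omega b)$ satisfies
$\bar g(\omega,1)\in K^*L^{*2}$.
\end{prop}

\begin{proof}
Let $P(m)$ be the minimal polynomial of $\mu=1/(x_0-\theta)$. Comparing
coefficients of $m^3$ and $m^2$, we find a monic quadratic $h\in\Q[m]$ with
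$$h^2-P=C(m^2+c_1m+c_0),\qquad c_0,c_1\in\Q.$$
Put $\omega=\mu+h(\mu)/\sqrt C$. This is not in $K$, and its trace and norm
to $K$ are $2\mu$ and $-c_1\mu-c_0$. Hence
$$N_{L/K}(a-\omega b)=y-\mu r,\qquad y:=a^2-c_0b^2,\quad r:=2ab+c_1b^2.$$
In particular $\mu=y(\omega,1)/r(\omega,1)$, so $\Q(\omega)=L$. With
$x:=x_0y-r$ we have
$x-\theta y=(x_0-\theta)N_{L/K}(a-\omega b)$, which gives both formulas.

Now set $b=1$. The polynomial
$$r^2\bigl(h(y/r)-\sqrt C\,(a-y/r)\bigr)$$
is monic of degree $4$ in $a$ and vanishes at $\omega$, so it equals
$g(a,1)$. Therefore $\bar g(\omega,1)=2h(\mu)\,r(\omega,1)^2$.
\end{proof}

\section{Descent}
\label{sect:descent}
We recall the standard facts about descent by $2$-isogeny; see \cite{Cas},
\cite{Fis}. The curve $E_D\colon Y^2=X^3+DX$ is $2$-isogenous to $E_{-4D}$.
Let $\delta_D$ be the homomorphism sending a point of $E_D$ to the class of
$X$ modulo squares, with $\delta_D(0,0)=D$. A class $d$ lies in its image if
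and only if there is a point on the $E_{-4D}$-torsor
$$\Gamma_{D,d}\colon\quad w^2=du^4+(D/d)t^4.$$
Note that $X_n=\Gamma_{Cn,C}$.

For a place $v$ put $W_v(D)=\delta_D(E_D(\Q_v))$. This group depends only on
$D$ modulo $4$-th powers. By local duality, $W_v(D)$ and $W_v(-4D)$ are
orthogonal complements for the Hilbert symbol $(\ ,\ )_v$. The Selmer group
$V_D$ consists of the $d\in\Q^*/\Q^{*2}$ lying in $W_v(D)$ for all $v$.

\begin{lemm}
\label{lem:local}
Let $p$ be an odd prime. If $\ord_p(D)=0$, then $W_p(D)$ consists of the
classes of units. If $\ord_p(D)$ is odd, then $W_p(D)=\gen D$. If
$\ord_p(D)=2$ and $p\equiv3\pmod4$, then $W_p(D)$ is trivial when $D$ is a
square, and is all of $\Q_p^*/\Q_p^{*2}$ otherwise.
\end{lemm}

\begin{proof}
The first case is that of good reduction. In the second, $W_p(D)$ and
$W_p(-4D)$ contain the nontrivial classes $D$ and $-D$, so both have order
$2$. In the third, let $D$ be a square and $d\in W_p(D)$. If $\ord_p(d)=0$,
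the terms $du^4$ and $(D/d)t^4$ have different valuations, so $d$ or $D/d$ is
a square. If $\ord_p(d)=1$, the terms must cancel to first order, making $-D$
a square, which is false. When $D$ is not a square, $-4D$ is one, and we
apply duality.
\end{proof}

The Cassels-Tate pairing on $\Sha(E_{-4D})$ induces an alternating form
$$[\ ,\ ]\colon V_D\times V_D\to\{\pm1\}.$$
Let $1\ne d\in V_D$ and $k=\Q(\sqrt d)$. By the Hasse norm theorem there is
$\xi=\xi_0+\xi_1\sqrt d\in k$ of norm $D/d$. Define
$$\ell=\xi_0w-d\xi_1u^2-(D/d)t^2.$$

\begin{prop}
\label{prop:pairing}
For each $v$ let $\lambda_v\in\Q_v^*/\Q_v^{*2}$ be any nonzero value of
$\ell$ on $\Gamma_{D,d}(\Q_v)$. Then
\begin{equation}
\label{eqn:CT}
[d,e]=\prod_v(\lambda_v,e)_v\qquad(e\in V_D).
\end{equation}
Furthermore:
\begin{itemize}
\item[(i)] given an embedding $\iota\colon k\to\Q_v$, we may take
$\lambda_v=\iota(\sqrt d\,\bar\xi)$;
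\item[(ii)] if $p$ is inert in $k$ and $\ord_p(2D)=0$, then $\lambda_p$ has
even valuation;
\item[(iii)] we may keep the same $\lambda_v$ when $\xi$ is multiplied by an
element of $\Q_v^{*2}(k\otimes\Q_v)^{*4}$ and $D$ by its norm.
\end{itemize}
\end{prop}

\begin{proof}
The form $\ell$ defines a tangent to the conic $w^2=dU^2+(D/d)V^2$, of which
$\Gamma_{D,d}$ is a double cover. So the divisor of $\ell/t^2$ is $2Z$, where
$Z$ is equivalent to the difference of the two points with $t=0$. This class
generates the kernel of $E_{-4D}\to E_D$. Hence the quaternion algebra
$(\ell/t^2,e)$ is unramified and corresponds to the image of $e$ in
$\Sha(E_{-4D})$. Now \eqref{eqn:CT} is Manin's description of the pairing
\cite[Theorem 6.2.3]{Sko}.

For (i), use the point $(\iota\sqrt d,1,0)$. Next, take a general local point
$(w,u,1)$. The element $\zeta=w+u^2\sqrt d$ has the same norm as $\xi$, so
$\xi=\zeta s/\bar s$ for some $s\in(k\otimes\Q_v)^*$. Then
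$$\ell=-\tfrac12N(\zeta-\xi)\equiv 2D\,N(s)\pmod{\Q_v^{*2}},$$
which gives (ii). If $\xi$ is multiplied by $c^2\eta^4$, with $c\in\Q_v^*$,
we may multiply $\zeta$ by $(cN\eta)^2$ and $s$ by $\eta^2$. This gives (iii).
\end{proof}

\begin{prop}
\label{prop:criterion}
Suppose that the radicals of $V_D$ and $V_{-4D}$ have dimensions $2$ and $1$.
Then $\Gamma_{D,d}(\Q)\ne\emptyset$ for every $d$ in the radical of $V_D$.
\end{prop}

\begin{proof}
Let $r$ be the $2^\infty$-Selmer corank of $E_D$. The dimensions of
$\delta_D(E_D(\Q))$ and $\delta_{-4D}(E_{-4D}(\Q))$ add up to the rank plus
$2$. The two isogenies are surjective on the divisible parts of the
Tate-Shafarevich groups, and compose to multiplication by $2$. So the
pre-images of the divisible parts in $V_D$ and $V_{-4D}$ have dimensions
adding up to $r+2$. They lie in the radicals, hence $r\le1$.

Let $\phi$ and $\hat\phi$ be the maps induced by the isogenies on the
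$2$-primary Tate-Shafarevich groups modulo their divisible parts. Then
$$\dim V_D+\dim V_{-4D}=r+2+\dim\ker\phi+\dim\ker\hat\phi.$$
The source and target of $\phi$ have square order, and its cokernel is dual
to $\ker\hat\phi$. So the last two terms have even sum. The left side is odd,
since alternating forms have even rank. Thus $r=1$, and by the $2$-converse
theorem the rank is $1$. The images of the rational points therefore fill up
both radicals.
\end{proof}

\section{Selmer groups in the pencil}
\label{sect:selmer}
If $C$ is a square then $S(\Q)\ne\emptyset$, so from now on we suppose it is
not. Let $\Sigma$ be a finite set of places containing $\infty$ and the
primes dividing $2C$, and let $U_\Sigma$ be the group of $\Sigma$-units
modulo squares. A \emph{datum} $\bn$ is a family of classes
$n_v\in\Q_v^*/\Q_v^{*4}$, for $v\in\Sigma$, with $X_{n_v}(\Q_v)\ne\emptyset$.
We attach to it the groups
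\begin{align*}
V&=\{\,d\in U_\Sigma\mid d\in W_v(Cn_v)\text{ for all }v\in\Sigma\,\},\\
V'&=\{\,d\in U_\Sigma\mid d\in W_v(-4Cn_v)\text{ for all }v\in\Sigma\,\}.
\end{align*}
Always $C\in V$. Global duality \cite[Theorem 8.7.9]{NSW} gives
\begin{equation}
\label{eqn:wiles}
\dim V-\dim V'=\sum_{v\in\Sigma}\bigl(\dim W_v(Cn_v)-1\bigr).
\end{equation}
We say that $n\in\Q^*$ \emph{realises} $\bn$ if it has class $n_v$ at each
$v\in\Sigma$, and $n=mq$ with $m$ a $\Sigma$-unit and $q\notin\Sigma$ prime.

\begin{prop}
\label{prop:realise}
Let $n=mq$ realise $\bn$, and put $D=Cn$. Then
$$V_D=V\times\gen D,\qquad V_{-4D}=V'\times\gen{-D},$$
and the elements of $V$ and $V'$ are squares at $q$. If the resulting forms
on $V$ and $V'$ have radicals $\gen C$ and $1$, then $X_n(\Q)\ne\emptyset$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:local}, $V_D\subset V\times\gen D$. For $d\in V$ we have
$(d,-D)_v=1$ at every $v\ne q$, since $-D\in W_v(-4D)$. By reciprocity, $d$
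is a square at $q$, so $d\in V_D$. The argument for $V'$ is the same. The
classes $D$ and $-D$ come from rational points, hence lie in the radicals,
and Proposition \ref{prop:criterion} applies.
\end{proof}

\begin{exam}
\label{exam:2}
Take $C=2$, $\Sigma=\{2,\infty\}$, and $n=-q$ with $q\equiv7\pmod8$. Then $n$
is a $2$-adic square, and $V$ and $V'$ lie in $\gen2$. The curve
$w^2=2u^4+4qt^4$ has no $2$-adic point, so $V'=1$. Hence
$X_n(\Q)\ne\emptyset$.
\end{exam}

We modify a datum one prime at a time, in the manner of \cite{MR}. There are
four \emph{moves}, each adjoining a prime $p$ to $\Sigma$. Let $\chi_p$ be
the Legendre symbol on $U_\Sigma$.
$$
\begin{array}{l|c|c|c|c}
\text{Move}&\text{Condition}&n_p&W_p(Cn_p)&W_p(-4Cn_p)\\
\hline
\text{padding}&\text{none}&\text{a unit}&\text{units}&\text{units}\\
\text{splitting}&\chi_p=1&Cp&\gen p&\gen p\\
\text{raising}&\chi_p(-1)=-1&-Cp^2&\text{all}&1\\
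\text{lowering}&\chi_p(-1)=-1,\ \chi_p(C)=1&Cp^2&1&\text{all}
\end{array}
$$
In each case $C\in W_p(Cn_p)$, so we obtain a new datum.

\begin{lemm}
\label{lem:moves}
Padding changes neither $V$ nor $V'$. Splitting adjoins $p$ to both. Raising
replaces $V'$ by $V'\cap\ker\chi_p$. It leaves $V$ unchanged if $\chi_p$ is
nontrivial on $V'$, and otherwise adjoins to $V$ one class $pe$, where
$e\in U_\Sigma$ depends only on $\chi_p$. Lowering does the same with $V$ and
$V'$ interchanged.
\end{lemm}

\begin{proof}
By quadratic reciprocity, $\chi_p$ determines the class of $p$ in
$\Q_v^*/\Q_v^{*2}$ for all $v\in\Sigma$, and these classes are trivial if
$\chi_p=1$. The rest follows from the table and \eqref{eqn:wiles}.
\end{proof}

Now let $G$ be an irreducible binary form over $\Q$ of degree $4$ or $8$,
with root $(\omega:1)$. A \emph{$G$-datum} is a datum together with nonempty
open sets $\Omega_v\subset\PP^1(\Q_v)$, for $v\in\Sigma$, on which $G$ has
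class $n_v$. We require $\Sigma$ to contain the primes below $8$ and those
dividing $ABC$, and $G$ to be integral and primitive outside $\Sigma$. A
\emph{realisation} is a pair of integers $(a,b)$, with $(a:b)$ in every
$\Omega_v$, such that $G(a,b)$ realises the datum.

\begin{lemm}
\label{lem:buny}
Under Bunyakovsky's conjecture, every $G$-datum has infinitely many
realisations.
\end{lemm}

\begin{proof}
After a substitution in ${\rm SL}_2(\Z)$ we have $(1:0)\in\Omega_\infty$.
Choose integers $a_0$ and $b$, with $b$ a $\Sigma$-unit, such that
$(a_0:b)\in\Omega_p$ for all primes $p\in\Sigma$. Let $N$ be a high power of
the product of these primes. Then $G(a_0+Nj,b)=mf(j)$, where $m$ is a
$\Sigma$-unit and $f\in\Z[j]$ is irreducible with positive leading
coefficient. Modulo a prime in $\Sigma$, $f$ is a nonzero constant. Modulo
any other prime $p$ it is nonzero, of degree less than $p$. So $f$ has no
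fixed prime divisor, and every large $j$ with $f(j)$ prime gives a
realisation.
\end{proof}

A $G$-datum can be padded at any prime. The other moves can be made at $p$
whenever there is an embedding $\iota\colon\Q(\omega)\to\Q_p$, because $G$
takes every class in any neighbourhood of the simple root $(\iota\omega:1)$.
By Chebotarev's theorem, any character of a finite subgroup of
$\Q(\omega)^*/\Q(\omega)^{*2}$ is the Legendre symbol for infinitely many
such embeddings.

\begin{coro}
\label{coro:shrink}
Let a $G$-datum be given. If $-1$ is not a square in $\Q(\omega)$, then by
raising we can replace $V'$ by $V'\cap\Q(\omega)^{*2}$ without changing $V$.
If $-1$ is not a square in $\Q(\omega,\sqrt C)$, then by lowering we can
replace $V$ by $V\cap\Q(\omega,\sqrt C)^{*2}$ without changing $V'$.
\end{coro}

\begin{proof}
If neither $-1$ nor $d$ is a square in the field in question, that field has
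infinitely many embeddings into fields $\Q_p$ with
$\chi_p(-1)=\chi_p(d)=-1$. Apply Lemma \ref{lem:moves} repeatedly.
\end{proof}

\section{Rational points in the generic case}
\label{sect:generic}
In this section we prove Theorem \ref{th:main}. First we identify the one
value of the pairing that is dictated by the Brauer group.

\begin{prop}
\label{prop:brauer}
Suppose that $F$ is irreducible and that $S$ has an adelic point orthogonal
to $\Br(S)$. Then there is an $F$-datum with the following property. If
$(x:y)\in\PP^1(\Q)$ lies in every $\Omega_v$, and $C$ and $\beta$ belong to
$V_D$ for $D=CF(x,y)$, then $[C,\beta]=1$.
\end{prop}

\begin{proof}
If $-ABC$ is a square then $C=\beta$ modulo squares, and any $F$-datum will
do. Suppose not. The quadric $Q\colon w^2=AX^2+BY^2+CZ^2$ has a rational
point, by the Hasse-Minkowski theorem. The tangent plane $\tau=0$ there cuts
out two lines, conjugate over $\Q(\sqrt{-ABC})$. So
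$$\cA=\bigl(\tau(w,x^2,y^2,z^2)/z^2,\,-ABC\bigr)$$
lies in $\Br(S)$; compare \cite[Example 6]{KT} and \cite[\S2]{Shaw}.

Take $\Sigma$ so large that $\cA$ vanishes on $S(\Q_v)$ for
$v\notin\Sigma$. Let $(P_v)$ be the given adelic point, moved slightly so
that $F(P_v)\ne0$ for $v\in\Sigma$. By the implicit function theorem, $P_v$
lies over an open set $\Omega_v$ such that every curve of the pencil over
$\Omega_v$ has a $\Q_v$-point at which $\cA$ takes the value $\cA(P_v)$.
Shrinking these sets gives an $F$-datum.

For $n=F(x,y)$, the conic $w^2=CU^2+nV^2$ is a smooth plane section of $Q$,
and it has a rational point since $C\in V_D$. Take $d=C$ in Proposition
\ref{prop:pairing}. On the conic, the divisor of $\tau/\ell$ is a norm from
$\Q(\sqrt{-ABC})$. So $(\tau/\ell,-ABC)$ is unramified there, hence constant.
By \eqref{eqn:CT} and reciprocity, $[C,\beta]=[C,-ABC]$ is computed by
summing the invariants of $\cA$ at any adelic point of $X_n$. We may choose
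these to be the invariants at $(P_v)$, whose sum is zero.
\end{proof}

Other values of the pairing can be varied. Fix a $G$-datum, and let
$1\ne d\in V$ be a square in $\Q(\omega)$. Suppose we have a form $\xi$ over
$\Q(\sqrt d)$ with
$$\xi\bar\xi=CG/d,\qquad \xi(\omega,1)=0.$$
We call
$$\rho=\sqrt d\;\bar\xi(\omega,1)\in\Q(\omega)^*$$
a \emph{residue} of $d$. For $d\in V'$ we make the same definition with $-4C$
in place of $C$.

\begin{lemm}
\label{lem:residue}
After padding the datum and shrinking the $\Omega_v$, the following holds.
Suppose that a move at $p$, using an embedding $\iota$ for which $\iota\rho$
is a unit, adjoins a class $\gamma=pe$ to the group containing $d$. Then
$\Omega_p$ can be chosen so that, in every realisation,
$$[d,\gamma]=c\,\Bigl(\frac{\iota\rho}{p}\Bigr),$$
where the sign $c$ depends only on the type of move and on $\chi_p$. This
remains true after further moves at primes where $\gamma$ is a square.
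\end{lemm}

\begin{proof}
Pad so that $\xi$ has integral coefficients outside $\Sigma$, and apply
Proposition \ref{prop:pairing} to $\xi(a,b)$. The degree of $\xi$ is even. So
by part (iii) we can shrink $\Omega_v$, for $v\in\Sigma$, until one
$\lambda_v$ serves for all its points. The product
$c=\prod_{v\in\Sigma}(\lambda_v,pe)_v$ then depends only on the type of move
and on $\chi_p$. Take $\Omega_p$ close to $(\iota\omega:1)$. By part (i) we
may take $\lambda_p=\iota\rho$, which contributes the Legendre symbol. Primes
where $\gamma$ is a square, such as $q$, contribute nothing. At the remaining
primes $\gamma$ and $\xi(a,b)$ are units, and parts (i) and (ii) show that
the factor is $1$.
\end{proof}

\begin{lemm}
\label{lem:beta}
Assume {\rm (a)}. Let $G$ be $F$, or the form $F(x,y)$ of Proposition
\ref{prop:base}. If $\beta$ lies in $V$, or in $V'$, then it has a residue
there which belongs to $K^*L^{*2}$ but not to $\Q^*L^{*2}$.
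\end{lemm}

\begin{proof}
Put $\epsilon=1$ in the case of $V$, and $\epsilon=-4$ in the case of $V'$.
We have $F=A\,N(x^2-\theta^2y^2)$, with $N$ the norm from $\Q(\sqrt\beta)$.
The local conditions on $\beta$ show that $\epsilon CA/\beta=-\epsilon C/B$
is a local norm at all $v\in\Sigma$, and it is a unit elsewhere. So it equals
$N\kappa$ for some $\kappa$. Take $\xi=\kappa(x^2-\theta^2y^2)$. Up to a
square, the residue is
$$A\theta^2\cdot2\theta^2\bar\kappa=-2B\bar\kappa.$$
If this were in $\Q^*L^{*2}$, then by Lemma \ref{lem:fields} one of $\pm BC$,
$\pm AC$ would be a square.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Label the coefficients so that $-C$ is not a square and, in case (b), so that
the prime $p$ in that condition divides $A$. Then neither of $\pm AB$ is a
square, and $-1\notin\gen{\beta,C}$. By Lemma \ref{lem:fields}, $-1$ is not a
square in $L$.

In case (b), let $S$ be everywhere locally soluble. We can choose an
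$F$-datum with $n_p=B$. All elements of $V$ and $V'$ then have even valuation
at $p$, while $\beta$ and $\beta C$ do not. Corollary \ref{coro:shrink}
yields $V=\gen C$ and $V'=1$. We conclude by Lemma \ref{lem:buny} and
Proposition \ref{prop:realise}.

In case (a) there are three steps.

\emph{Step 1: the first descent.} Start with the datum of Proposition
\ref{prop:brauer}, and raise until $V'\subset\gen\beta$. If $L=K$, put $G=F$.
Otherwise choose a realisation, with prime $q_0$. Rescale it to $(x_0,1)$,
and put $n_0=F(x_0,1)$ and $D_0=Cn_0$. Then $X_{n_0}$ is everywhere locally
soluble, $\ord_{q_0}(D_0)$ is odd, $q_0\nmid ABC$, and
$V_{-4D_0}\subset\gen{\beta,-D_0}$.

Let $G$ be the form of degree $8$ given by Proposition \ref{prop:base}.
Define a $G$-datum by taking $\Sigma$ large, $n_v=n_0$, and $\Omega_v$ a
small neighbourhood of $(1:0)$. Its groups are $V_{D_0}$ and $V_{-4D_0}$, and
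Proposition \ref{prop:brauer} applies to its realisations.

In either case $G$ has root field $L$, and by Corollary \ref{coro:shrink} we
may arrange that
$$\gen C\subset V\subset\gen{C,\beta},\qquad V'\subset\gen\beta.$$
We now do the padding required by Lemma \ref{lem:residue} for all the
residues used below.

\emph{Step 2: the group $V$.} If $V=\gen C$ we do nothing. Otherwise
$V=\gen{C,\beta}$ and $L\ne K$. Let $\rho_\beta$ be the residue from Lemma
\ref{lem:beta}. There is $\kappa\in\Q(\sqrt C)$ of norm $n_0$, and the form
$\xi=\kappa g$ gives the residue
$\rho_C=\sqrt C\,\bar\kappa\,\bar g(\omega,1)$ of $C$. By Proposition
\ref{prop:base},
$$N_{L/K}(\rho_C)\equiv-Cn_0=-D_0\pmod{K^{*2}}.$$
This is not a square in $K$, since $-D_0\notin\gen\beta$. So
$\rho_C\notin K^*L^{*2}$. It follows that $\rho_C$ and $\rho_\beta$ are
independent modulo $\Q^*L^{*2}$.

Choose a character $\chi$ of $U_\Sigma$ with $\chi(C)=\chi(\beta)=1$ and
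$\chi(-1)=-1$. By the independence, there are embeddings
$\iota\colon L\to\Q_p$ with $\chi_p=\chi$ for which $\iota\rho_C$ and
$\iota\rho_\beta$ have any prescribed Legendre symbols. Since $\chi$ is
trivial on $V'$, raising at $p$ adjoins a class $\gamma$ to $V$ and leaves
$V'$ unchanged. By Lemma \ref{lem:residue}, we can choose $\iota$ so that
$$[C,\gamma]=1,\qquad[\beta,\gamma]=-1$$
in every realisation. Also $[C,\beta]=1$, by Proposition \ref{prop:brauer}.
So the radical of $V=\gen{C,\beta,\gamma}$ is $\gen C$.

\emph{Step 3: the group $V'$.} If $V'=1$ we do nothing. Otherwise
$V'=\gen\beta$. The group generated by $V$ and $\beta$ does not contain $-1$,
because $\gamma$, if present, has odd valuation at $p$. Choose a character of
$U_\Sigma$ which is trivial on this group and nontrivial on $-1$. Lowering at
a prime with this character adjoins a class $\gamma'$ to $V'$, and changes
neither $V$ nor the values of the pairing found in Step 2. By Lemmas
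\ref{lem:residue} and \ref{lem:beta}, we can choose the embedding so that
$[\beta,\gamma']=-1$. Then $V'$ is nondegenerate.

Lemma \ref{lem:buny} provides a realisation $(a,b)$. The number $n=G(a,b)$ is
a value of $F$, and $X_n(\Q)\ne\emptyset$ by Proposition \ref{prop:realise}.
\end{proof}

\section{The non-generic case}
\label{sect:non-gen}
When (c) fails, $-1$ may be a square in $L$. Lowering is then impossible, and
$V$ may stay large. We need to control the entire pairing.

\begin{prop}
\label{prop:governing}
For any datum $\bn$ there is a finite Galois extension $M/\Q$, unramified
outside $\Sigma$ and containing the square roots of $U_\Sigma$, with the
following property. Let $H\subset\Gal(M/\Q)$ be a subgroup. Let $\psi$ be an
alternating form on $U_\Sigma$ whose radical contains every $d$ with
$\sqrt d$ fixed by $H$. Then there is an element $c$ of the commutator
subgroup of $H$ such that, if $mq$ realises $\bn$, and if $q$ and $q'$ have
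Frobenius elements $\varphi$ and $\varphi c$, then $mq'$ realises $\bn$, and
its forms on $V$ and $V'$ are those of $mq$ multiplied by $\psi$.
\end{prop}

\begin{proof}
Let $\mathfrak f$ be $16$ times the product of the primes in $\Sigma$. For
$1\ne d\in U_\Sigma$ let $M_d$ be the narrow ray class field of $\Q(\sqrt d)$
modulo $\mathfrak f$, and let $M$ be the compositum. Each $M_d$ is Galois
over $\Q$ and contains the $\mathfrak f$-th roots of unity. Regard
$\sigma\in H$ as a linear form $U_\Sigma\to\Z/2$. Then $\psi$ is a product of
forms
\begin{equation}
\label{eqn:wedge}
(d,e)\mapsto(-1)^{\sigma(d)\tau(e)+\sigma(e)\tau(d)}\qquad(\sigma,\tau\in H),
\end{equation}
and we let $c$ be the product of the corresponding commutators. Since
$q'\equiv q\pmod{\mathfrak f}$, the number $mq'$ realises $\bn$.

Let $d\ne1$ and $e$ both lie in $V$, or both in $V'$. Identify
$\Gal(M_d/\Q(\sqrt d))$ with the ray class group. The commutator
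$\sigma\tau\sigma^{-1}\tau^{-1}$ restricts to
$\mathfrak a/\bar{\mathfrak a}$, where $\mathfrak a$ is $1$, $\sigma$,
$\tau^{-1}$, or $\sigma\tau$ according as $(\sigma(d),\tau(d))$ is $(0,0)$,
$(0,1)$, $(1,0)$, or $(1,1)$. In each case $\mathfrak a$ acts on $\sqrt e$ by
the sign \eqref{eqn:wedge}. So $c$ is represented by
$\mathfrak a/\bar{\mathfrak a}$, for a prime ideal $\mathfrak a$ of large
prime norm with $\leg e{N\mathfrak a}=\psi(d,e)$.

The primes $q$ and $q'$ split in $\Q(\sqrt d)$. For suitable primes above
them we have
$$\mathfrak q'=\eta\,\mathfrak q\,\mathfrak a/\bar{\mathfrak a},$$
where $N\eta=q'/q$ and $\eta$ is a $4$-th power at all places over $\Sigma$.
Compute the two pairings by Proposition \ref{prop:pairing}, using $\xi$ and
$\xi\eta$. The factors at $\Sigma$ agree. Those at $q$, at $q'$, and at inert
primes outside $\Sigma$ are trivial. At any other prime
$p=\mathfrak p\bar{\mathfrak p}$ the factor is $\leg ep$ raised to the power
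$\ord_{\mathfrak p}(\xi)$, and the parity of this exponent changes only when
$p=N\mathfrak a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:count}]
Start with the same $F$-datum as in the proof of Theorem \ref{th:main}, in
case (a) or (b). We may suppose that $C\ne\beta$ modulo squares: this is
automatic under (b), and otherwise Theorem \ref{th:main} applies. Raise until
$V'\subset\gen\beta$. In case (b), the class $\beta$ lies in neither $V$ nor
$V'$.

If $V'=\gen\beta$, split at a prime $p$, chosen by Lemmas \ref{lem:residue}
and \ref{lem:beta} so that $[\beta,p]=-1$ on $V'=\gen{\beta,p}$. Next raise
once or twice, at primes where $V'$ consists of squares, so that $\dim V$ is
odd. If $\beta\in V$, choose the last of these primes so that the new class
$\gamma$ has $[\beta,\gamma]=-1$.

In every realisation, $V'$ is now nondegenerate. If $\beta\in V$, then
$[\beta,\ ]$ is a nontrivial character of $V$, trivial on $\gen{\beta,C}$.
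Since $V/\gen C$ has even dimension, there is an alternating form on $V$ with
radical $\gen C$ for which, if $\beta\in V$, pairing with $\beta$ gives this
same character. The ratio of this form to the actual one extends to an
alternating form $\psi$ on $U_\Sigma/\gen\beta$. Note that $\psi$ is trivial
on $V'$.

Take the realisations given by the polynomial $f$ of Lemma \ref{lem:buny},
whose root field is $K$. Let $M$ be as in Proposition \ref{prop:governing},
and $H=\Gal(MK/K)$. Choose a realisation whose Frobenius $\varphi\in H$
occurs infinitely often. Form $\psi$ as above, and let $c$ be given by the
proposition. By (B$^*$) there is a realisation with Frobenius $\varphi c$. Its
radicals are $\gen C$ and $1$, so $S(\Q)\ne\emptyset$.

By \cite[Theorem 1.1]{Shaw}, the number of triples of height at most $T$ with
a Brauer-Manin obstruction to the Hasse principle is asymptotic to a positive
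multiple of $(T\log T)^{3/2}$. It remains to count the triples satisfying
neither (a) nor (b). Up to order and signs, they have the form
$(ra^2,sb^2,sc^2)$, with $r$ and $s$ squarefree and $r\mid2sbc$. Write the
odd part of $r$ as $r_1r_2r_3$, with $r_1\mid s$, $r_2\mid b$, $r_3\mid c$.
The number of such triples is
$$\ll\sum_{r_1,r_2,r_3}\Bigl(\frac{T}{r_1r_2r_3}\Bigr)^{1/2}
\sum_{s\le T,\ r_1\mid s}\frac{T}{s\,r_2r_3}\ll T^{3/2}\log T,$$
which is of smaller order.
\end{proof}

\begin{rema}
\label{rema:end}
We have not settled the surfaces satisfying neither (a) nor (b), which
include those of the kind found in Examples 4, 7, and 8 of \cite{KT}. For
them, Lemma \ref{lem:fields} or Lemma \ref{lem:beta} fails, and higher
descents appear to be needed. We also make no claim about weak approximation.
\end{rema}

\section{Almost all surfaces}
\label{sect:almost}
Here we prove Theorem \ref{th:almost}. We use the fact that when
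$p\equiv3\pmod4$ and $\leg{-AB}p=1$, the form $F$ has a simple root modulo
$p$, so its values are available for raising or lowering at $p$.

\begin{proof}[Proof of Theorem \ref{th:almost}{\rm (i)}]
A surface with real points has a positive coefficient, so we may suppose
$C>0$. Fix a small $\eps>0$, and put $P_0=\eps^{-2}$ and $\cL=\log T$.
``Bounded'' will mean bounded in terms of $\eps$, while the constants in
$O(\eps)$ are absolute. We show that, for large $T$, there are $O(\eps T^3)$
counterexamples.

\emph{Step 1: the coefficient $C$.} Let $C_1$ be the part of $C$ composed of
primes greater than $P_0$. Let $\Sigma$ consist of $\infty$, the primes up to
$P_0$, and the primes dividing $C_1$. Let $\nu$ be a large bounded exponent,
to be chosen last. Discarding $O(\eps T)$ values of $C$, we may assume:
\begin{itemize}
\item[(1)] $C_1>1$ is squarefree, has at most $2\log\cL$ prime factors, and
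$\sum_{p\mid C_1}1/p\le\eps$;
\item[(2)] the number of $d\in U_\Sigma$ with $(d,-C)_p=1$ for all
$p\mid C_1$ is bounded;
\item[(3)] $\sum_{p\le P}\leg dp=o(P/\log P)$ uniformly for
$1\ne d\in U_\Sigma$, where $P=\cL^{100}$;
\item[(4)] whenever $c\mid C_1$, $r\le\cL^\nu$, $c\nmid r$, and
$N\le T\cL^\nu$, the sum of $\leg qc\log q$ over the primes $q\le N$ in any
class modulo $r$ is $O(T\cL^{-\nu})$.
\end{itemize}

Statement (1) is elementary; the mean of the sum is at most $\eps^2$. In (2),
a subgroup of bounded index consists of positive divisors of $C_1$ which are
norms from $\Q(\sqrt{-C})$. By genus theory there are at most $2^{1+r_4}$ of
these, where $r_4$ is the $4$-rank of the class group. The mean of $2^{r_4}$
over imaginary quadratic fields is bounded \cite{FK}, which gives (2).

For (3) and (4) we use the bilinear estimate of \cite[Lemma 4]{HB}. Summed
over dyadic ranges it gives, for $|b_q|\le1$,
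$$\sum_{Z<c\le T}\frac1c\,\Bigl|\sum_{q\le N}b_q\Bigl(\frac qc\Bigr)\Bigr|
\ll N\bigl(Z^{-1/32}+\cL N^{-1/32}\bigr),$$
where $c$ is odd and squarefree and $q$ is an odd prime. At most $T/c$ values
of $C$ are multiples of $c$. In (3), write $d=ec$ with $e$ bounded and
$c\mid C_1$, use quadratic reciprocity, and take $Z=(\log P)^{100}$. In (4),
restrict $N$ to multiples of $T\cL^{-\nu-1}$, leaving $\cL^{O(\nu)}$ sums,
and take $Z$ to be a large power of $\cL$. In both cases the divisors $c>Z$
exclude only $o(T)$ values of $C$, and the Siegel-Walfisz theorem deals with
$c\le Z$.

\emph{Step 2: the datum.} Discarding $O(\eps T^3)$ triples, we may suppose
that $|B|\ge\eps T$ and that $\ord_p(ABC)$ is bounded for $p\le P_0$. At such
$p$ the coefficients lie in boundedly many classes modulo $\Z_p^{*4}$. So if
$S(\Q_p)\ne\emptyset$, there is a primitive pair in $\Z_p^2$ at which $F$
takes a value $n_p$ of bounded valuation with $X_{n_p}(\Q_p)\ne\emptyset$.
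The valuation and class of $n_p$ depend only on congruences to a bounded
power of $p$. We fix $C$, the sign of $B$, and $(A,B)$ modulo the product
$N_0$ of these powers.

Give $n_\infty$ the sign of $B$, and let $n_p$ be any square unit for
$p\mid C_1$. This defines a datum whose groups do not depend on the last
choices. By (2), the order of $V$ is bounded. By \eqref{eqn:wiles}, so is the
order of $V'$.

Let $J$ be a large bounded integer. Using (3), attach to each
$d\in V\smallsetminus\gen C$ a set of $J$ primes $p\le P$ outside $\Sigma$,
with $\chi_p(-1)=\chi_p(d)=-1$ and $\chi_p(C)=1$. To each $1\ne d\in V'$
attach $J$ such primes with $\chi_p(-1)=\chi_p(d)=-1$. Take all these primes
distinct, and let $N_1$ be $N_0$ times the product of their cubes. Then $N_1$
is at most a bounded power of $\cL$, and is prime to $C_1$.

At each of these primes, at least a quarter of the pairs $(A,B)$ have
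$\leg{-AB}p=1$. So outside a proportion $O(\eps)$ of the classes modulo
$N_1$, every $d$ has an attached prime with this property, and no attached
prime divides both $A$ and $B$. Fix one of the remaining classes. By Lemma
\ref{lem:moves} we can reach $V=\gen C$ and $V'=1$ with moves at attached
primes. At the unused attached primes we require $F(x,y)$ to be a unit.

We obtain a primitive class of pairs $(x,y)$ modulo $N_1$ and an integer $m$,
of the sign of $B$, such that $F(x,y)/m$ is always an integer prime to $N_1$.
Here $m\mid N_1$, and $N_1/m$ has the same prime factors as $N_1$. By
Proposition \ref{prop:realise}, $S(\Q)\ne\emptyset$ as soon as some pair in
the class gives a value $n=mq$, with $q>T$ prime and $\leg np=1$ for all
$p\mid C_1$.

\emph{Step 3: the second moment.} Put $Y=N_1^3\cL^8$. Let $\cX$ be the set of
coprime pairs in our class with $1\le x\le Y$ and
$2Y/\eps\le y\le3Y/\eps$. Then $F(x,y)/m>T$ on $\cX$. Define $\vartheta(n)$
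to be $(\varphi(N_1)/N_1)\log q$ if $n=mq$ with $q$ prime, and $0$ otherwise,
where $\varphi$ is now Euler's function. Set
$$f(n)=\vartheta(n)\sum_{c\mid C_1}\Bigl(\frac nc\Bigr),\qquad
R(A,B)=\frac1{|\cX|}\sum_{(x,y)\in\cX}f(Ax^4+By^4).$$
If $R\ne0$ then $S(\Q)\ne\emptyset$. Let $\EE$ denote the average over all
$(A,B)$ in the fixed class, with $|A|\le T$, $\eps T\le|B|\le T$, and the
fixed sign of $B$.

Take distinct pairs $(x_i,y_i)\in\cX$, for $i=1,2$, and put
$$n_i=Ax_i^4+By_i^4,\qquad\Delta=|x_1^4y_2^4-x_2^4y_1^4|\ne0.$$
Then $(n_1,n_2)$ runs over the points of a parallelogram that lie in certain
classes modulo $N_1\Delta$. This modulus is at most a bounded power of $\cL$.
Cut the parallelogram into squares of side $T$ divided by a large bounded
power of $\cL$, discarding those on the boundary. On each square and each
class, the sums over $n_1$ and $n_2$ separate.

Expand $f(n_1)f(n_2)$ into at most $\cL^4$ terms indexed by $(c_1,c_2)$. By
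(4), for $\nu$ large, the terms with $c_1\nmid\Delta$ or $c_2\nmid\Delta$
contribute $o(1)$ to the average. Each other term is at most
$\EE\,\vartheta(n_1)\vartheta(n_2)$, which by Siegel-Walfisz is asymptotic to
a product of local densities. The density at $p$ is $1$, unless
$p\mid\Delta$ and $p\nmid N_1$. In that case $n_1$ and $n_2$ are proportional
nonzero linear forms modulo $p$, and the density is $p/(p-1)$. Hence
$$\EE\,f(n_1)f(n_2)\le(1+o(1))\prod_{p\mid\Delta,\ p\nmid N_1}(1+h(p)),$$
where $h(p)=4$ for $p\mid C_1$ and $h(p)=1/(p-1)$ otherwise. The same
argument, with $n_1$ completed to a basis of the integral linear forms in
$(A,B)$, gives $\EE\,f(n_1)=1+o(1)$.

We now average over $(x_2,y_2)$. For $c$ squarefree and prime to $N_1$, the
condition $c\mid\Delta$ confines this pair to at most $4^{\omega(c)}$
lattices of index $c$, where $\omega(c)$ is the number of prime factors. If
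$c\le Y/N_1$, each lattice contains a proportion $O(1/c)$ of $\cX$, with an
absolute constant. Otherwise it contains $O_\eps(Y^2/c+1)$ primitive pairs of
the required size, a proportion $O_\eps(N_1^3/Y)$. By (1), the sum of
$\prod_{p\mid c}4h(p)$ over all relevant $c$ is $O(\cL^7)$, so the large $c$
contribute $o(1)$. The small $c$ contribute
$$1+O\Bigl(\prod_{p>P_0}\Bigl(1+\frac{4h(p)}p\Bigr)-1\Bigr)=1+O(\eps).$$
The diagonal terms contribute $O(\cL^6/|\cX|)=o(1)$ to $\EE R^2$. Thus
$\EE(R-1)^2=O(\eps)+o(1)$, and $R$ vanishes for a proportion $O(\eps)$ of the
pairs $(A,B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:almost}{\rm (ii)}]
We treat each sign of $A$ separately. Interchanging $B$ and $C$ if necessary,
we may suppose that $A>0$ or $C>0$, and give $n_\infty$ the sign of $A$. For
$\alpha\in\hat\Z$ let $\delta_N(\alpha)$ be the relative upper density of the
counterexamples among the integers $A\equiv\alpha\pmod{N!}$ of this sign. By
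dominated convergence, it suffices to show that $\delta_N(\alpha)\to0$ for
almost all $\alpha$.

Let $\Sigma_0$ consist of $\infty$ and the primes dividing $2BC$. We may
suppose that $\alpha$ has no zero component, and that the surface with
$A=\alpha$ has points at the primes of $\Sigma_0$; otherwise
$\delta_N(\alpha)=0$ for large $N$. For almost all $\alpha$, each character of
$U_{\Sigma_0}$ which is nontrivial on $-1$ equals $\chi_p$ for infinitely
many $p$ with $\leg{-\alpha B}p=1$. So by raising we get a datum with $V'=1$
and $\dim V$ odd, in which each $n_p$ is a value of $\alpha x^4+By^4$ on
$\Z_p^2$. Let $m$ be the $\Sigma$-unit with the valuations of these values
and the sign of $A$.

Fix an integer $x_0>0$ approximating the local values of $x$. For large $N$
take an integer $A_0\equiv\alpha\pmod{N!}$, and put $W=N!\,x_0^4/m$. Choose
$y_0$ approximating the local values of $y$, such that
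$b=(A_0x_0^4+By_0^4)/m$ is prime to $W$. This is possible since $B$ is a unit
outside $\Sigma$. For $A=A_0+N!\,a$ and $y=y_0+N!\,x_0^4j$ we have
$$(Ax_0^4+By^4)/m=b+W(a+h(j)),$$
where $h\in\Z[j]$ is a quartic whose leading coefficient is composed of
primes dividing $W$. For large $N$, all primes up to $N$ divide $W$, and $mq$
realises the datum for every prime $q\equiv b\pmod W$.

Let $M$ be as in Proposition \ref{prop:governing}. We may suppose that the
conductor of its maximal abelian subfield divides $W$. Apply the proposition
with $H=\Gal(M/\Q)$. It gives a conjugacy class, compatible with the class of
$b$ modulo $W$, such that $X_{mq}(\Q)\ne\emptyset$ whenever
$q\equiv b\pmod W$ has its Frobenius there. Call these primes \emph{good}.
They have positive density. By the Siegel-Walfisz theorem for number fields
\cite{Gol}, they are equidistributed among the reduced classes modulo $Wr$
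above $b$, for $r$ up to any fixed power of $\cL=\log T$, with a saving of
any power of $\cL$.

We finish with the circle method, as in \cite{DH}. Let $I$ be the interval of
those $a$ for which $A$ has the given sign and $|A|\le T$. On $I$ define
$f(k)=c\log(b+Wk)-1$ if $b+Wk$ is a good prime, and $f(k)=-1$ otherwise, with
the constant $c$ chosen so that the mean of $f$ tends to $0$. Put $f=0$
outside $I$. Let $J=\lfloor T^{1/4}/\cL\rfloor$, and
$$\hat f(t)=\sum_kf(k)e^{2\pi ikt},\qquad
g(t)=\frac1J\sum_{j=1}^Je^{2\pi ih(j)t}.$$
We have $h(j)=o(T)$ for $j\le J$. So, with $o(T)$ exceptions, a
counterexample has $f(a+h(j))=-1$ for all $j\le J$. By Parseval's identity,
the number of counterexamples is at most
$$o(T)+\int_0^1|\hat f(t)|^2|g(t)|^2\,dt.$$

By Weyl's inequality, in the form \cite[Lemma 4.4]{GT}, there is a power $Q$
of $\cL$ such that $|g(t)|\le1/\cL$ unless $t=u/r+\eta$ with $(u,r)=1$,
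$r\le Q$, and $|\eta|\le Q/T$. Since $\int|\hat f|^2\ll T\cL$, the complement
of these arcs contributes $o(T)$. On the arcs, equidistribution gives
$$\hat f(t)=\sigma(u,r)\sum_{k\in I}e^{2\pi ik\eta}+O(T/Q^{10}).$$
Here $\sigma(u,1)=0$, and for $r>1$ the number $\sigma(u,r)$ is the mean of
$e^{2\pi iku/r}$ over the $k$ modulo $r$ with $(b+Wk,r)=1$. It vanishes if a
prime $p$ divides both $r$ and $W$, by invariance under $k\mapsto k+r/p$.
Otherwise $r>N$ and $|\sigma(u,r)|\le1/\varphi(r)$. In this last case Hua's
bound for complete sums \cite[Theorem 7.1]{Vau} gives $g(t)\ll r^{-1/5}$ for
large $T$, with an absolute constant. So the arcs contribute
$$\ll o(T)+|I|\sum_{r>N}\frac{r^{-2/5}}{\varphi(r)}\ll o(T)+|I|\,N^{-2/5}.$$
Hence $\delta_N(\alpha)\ll N^{-2/5}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BSD} A. O. Bender and P. Swinnerton-Dyer, \emph{Solubility of certain
pencils of curves of genus 1, and of the intersection of two quadrics in
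$\PP^4$}, Proc. London Math. Soc. \textbf{83} (2001).

\bibitem{BZ} T. Browning and A. Zanoli, \emph{99.99\% of cubic surfaces have
a rational point}, arXiv:2611.33932.

\bibitem{Cas} J. W. S. Cassels, \emph{Arithmetic on curves of genus 1}, IV
and VIII, J. reine angew. Math. \textbf{211} (1962) and \textbf{217} (1965).

\bibitem{CT} J.-L. Colliot-Th\'el\`ene, \emph{Hasse principle for pencils of
curves of genus one whose Jacobians have a rational 2-division point}, in
Rational points on algebraic varieties, Progr. Math. \textbf{199}, 2001.

\bibitem{angers} J.-L. Colliot-Th\'el\`ene and J.-J. Sansuc, \emph{La descente
sur les vari\'et\'es rationnelles}, in Journ\'ees de g\'eom\'etrie
alg\'ebrique d'Angers, 1980.

\bibitem{CTSSD} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, and
P. Swinnerton-Dyer, \emph{Intersections of two quadrics and Ch\^atelet
surfaces}, J. reine angew. Math. \textbf{373} and \textbf{374} (1987).

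\bibitem{CTSk} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{Hasse
principles from BSD for small Selmer corank}, arXiv:2612.02859.

\bibitem{CSS} J.-L. Colliot-Th\'el\`ene, A. N. Skorobogatov, and
P. Swinnerton-Dyer, \emph{Hasse principle for pencils of curves of genus one
whose Jacobians have rational 2-division points}, Invent. Math. \textbf{134}
(1998).

\bibitem{CTSD} J.-L. Colliot-Th\'el\`ene and P. Swinnerton-Dyer, \emph{Hasse
principle and weak approximation for pencils of Severi-Brauer and similar
varieties}, J. reine angew. Math. \textbf{453} (1994).

\bibitem{Corn} P. Corn, \emph{The Brauer-Manin obstruction on del Pezzo
surfaces of degree 2}, Proc. London Math. Soc. \textbf{95} (2007).

\bibitem{DH} H. Davenport and H. Heilbronn, \emph{Note on a result in the
additive theory of numbers}, Proc. London Math. Soc. \textbf{43} (1937).

\bibitem{Fis} T. Fisher, \emph{Higher descents on an elliptic curve with a
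rational 2-torsion point}, arXiv:1509.03234.

\bibitem{FK} \'E. Fouvry and J. Kl\"uners, \emph{On the 4-rank of class groups
of quadratic number fields}, Invent. Math. \textbf{167} (2007).

\bibitem{FS} C. Frei and E. Sofos, \emph{Random conic bundle surfaces satisfy
the Hasse principle}, arXiv:2604.07047.

\bibitem{Gol} L. J. Goldstein, \emph{A generalization of the Siegel-Walfisz
theorem}, Trans. Amer. Math. Soc. \textbf{149} (1970).

\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of
polynomial orbits on nilmanifolds}, Ann. of Math. \textbf{175} (2012).

\bibitem{Har} Y. Harpaz, \emph{Second descent and rational points on Kummer
varieties}, Proc. London Math. Soc. \textbf{118} (2019).

\bibitem{HB} D. R. Heath-Brown, \emph{The size of Selmer groups for the
congruent number problem}, Invent. Math. \textbf{111} (1993).

\bibitem{KT} A. Kresch and Yu. Tschinkel, \emph{On the arithmetic of del Pezzo
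surfaces of degree 2}, Proc. London Math. Soc. \textbf{89} (2004).

\bibitem{MR} B. Mazur and K. Rubin, \emph{Ranks of twists of elliptic curves
and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010).

\bibitem{NSW} J. Neukirch, A. Schmidt, and K. Wingberg, \emph{Cohomology of
number fields}, 2nd ed., Springer, 2008.

\bibitem{OA} OpenAI, \emph{A pointwise 2-converse for elliptic curves with
rational two-torsion}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Shaw} H. C. Shaw, \emph{Diagonal del Pezzo surfaces of degree 2 with
a Brauer-Manin obstruction}, arXiv:2405.10693.

\bibitem{Sko} A. N. Skorobogatov, \emph{Torsors and rational points},
Cambridge Univ. Press, 2001.

\bibitem{SS} A. N. Skorobogatov and E. Sofos, \emph{Schinzel Hypothesis on
average and rational points}, Invent. Math. \textbf{231} (2023).

\bibitem{SD} P. Swinnerton-Dyer, \emph{Rational points on certain
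intersections of two quadrics}, in Abelian varieties (Egloffstein, 1993), de
Gruyter, 1995.

\bibitem{Vau} R. C. Vaughan, \emph{The Hardy-Littlewood method}, 2nd ed.,
Cambridge Univ. Press, 1997.

\bibitem{Wit} O. Wittenberg, \emph{Intersections de deux quadriques et
pinceaux de courbes de genre 1}, Lecture Notes in Math. \textbf{1901},
Springer, 2007.

\end{thebibliography}
\end{document}
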